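\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\p}{\partial}

\begin{document}
\title{Dissipative time reversal and the control of wave maps in uniform time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exact controllability of wave maps in two or more space dimensions, for data of arbitrary size. The large-data results available so far concern maps defined on a circle, and their control time generally depends on the data. We send through the domain a thin null layer, with a lateral boundary condition chosen so that the deviation of the map from a geodesic solves a dissipative problem. The map leaves the layer close to a solution of the linear wave equation, and time reversal with a Neumann series then gives exact control. In the energy-critical dimension two, any two smooth states with values in a hyperbolic manifold can be joined by boundary control, in a time that depends only on the diameter of the domain. In higher dimensions, and for spheres, the same holds for states whose free evolution stays smooth for a fixed time.
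\end{abstract}

\maketitle

\section{Introduction}

We study the exact controllability of wave maps, the solutions of the wave equation with values in a Riemannian manifold. The task is to steer one given state to another by acting only on the boundary of the domain, or on a part of its interior. For the linear wave equation the answer is classical \cite{Russell,BLR}, and the time needed is set by the geometry alone. For defocusing scalar equations, large data were treated in \cite{DLZ,JL} by damping the solution until it nears an equilibrium, applying a local result, and reversing time. The damping lasts longer for larger data. Dehman, Lebeau and Zuazua \cite{DLZ} asked whether a time independent of the data can be used instead; see also \cite{ZZ}.

The control of wave maps has been investigated only recently. Krieger and Xiang \cite{KX} considered maps from a circle to a sphere, below an energy threshold. Coron, Krieger and Xiang removed the threshold \cite{CKX1}. They then proved, for any compact target, that two states on the circle can be joined exactly when they are homotopic \cite{CKX2}. They also obtained a uniform time between steady states, as a partial answer to the question of \cite{DLZ}. All of this work is in one space dimension. We know of no large-data controllability result for wave maps in dimension two or higher, even with a time that depends on the data.

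Our starting point is an idea from photoacoustic tomography. Nguyen and Kunyansky \cite{NK} reconstruct a wave in a reflecting cavity, where energy is conserved and ordinary time reversal fails. They impose a relation between two first derivatives on the boundary. The exact solution satisfies this relation, while the error is dissipated by it. A Neumann series removes what is left.

In the present paper we use this principle in a nonlinear setting, where the role of the exact solution is played by a geodesic. We impose a relation between two null derivatives on the side of a thin null layer. The geodesic satisfies it, and the curvature of the curves traced by the map is dissipated across the layer. The layer can be made as dissipative as we wish while remaining thin, so large data cost no extra time. For targets of constant curvature $\pm1$ we obtain exact boundary controllability in uniform time, in every dimension $d\ge2$, under a condition that excludes blow-up (Theorem~\ref{T:main}). For $d=2$ and hyperbolic targets that condition always holds (Corollary~\ref{C:2d}). For such targets we also extend the homotopy criterion of \cite{CKX2} to smooth states on the two-dimensional torus, with uniform time (Theorem~\ref{T:torus}).

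Several other ingredients are borrowed. The passage from decay to control by time reversal is Russell's principle \cite{Russell}, and our Neumann series is of the kind used in \cite{SU,NK}. The equations in the layer are Pohlmeyer's reduction \cite{Pohl}. They are known in optics as the Maxwell--Bloch system, which describes a pulse in an absorbing medium \cite{Lamb}. The use of a large auxiliary solution recalls Coron's return method \cite{Coron}, and the geometry recalls Christodoulou's short pulses \cite{Chr}.

\section{Formulation of the problem and preliminaries}

\subsection{The control problem}

Let $d\ge2$. Let $N$ be a complete connected Riemannian manifold of dimension $n\ge2$ and constant sectional curvature $\kappa\in\{1,-1\}$. We write $D$ for the covariant derivative along a map. A map $\phi(t,x)$ into $N$ is a wave map if
\begin{equation}\label{E:wm}
D_t\p_t\phi-\sum_{i=1}^d D_{x_i}\p_{x_i}\phi=0 .
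\end{equation}
Its state at time $t$ is $\phi[t]=(\phi,\p_t\phi)(t,\cdot)$. Let $B_R\subset\R^d$ be the closed ball of radius $R$ centered at the origin. Equation (\ref{E:wm}) is invariant under scaling, so we work in $B_1$.

\begin{problem}\label{P:main}
Find $T_0$, independent of the data, with the following property. For $T\ge T_0$ and smooth states $U_0,U_1$ on $B_1$, there is a wave map on $[0,T]\times B_1$ with $\phi[0]=U_0$ and $\phi[T]=U_1$.
\end{problem}

The restriction of such a map to the boundary of any domain in $B_1$ is a Dirichlet control for that domain.

Wave maps can blow up \cite{Shatah}, and no control can prevent a singularity inside the cone $|x|<1-t$. Some condition on the states is therefore necessary in general. We use the following one.

\begin{condition}\label{A:reg}
The state $U$ is the restriction to $B_1$ of $\phi^\circ[0]$, for some smooth wave map $\phi^\circ$ on $[0,10]\times\R^d$.
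\end{condition}

For $U=(\phi_0,\phi_1)$ we put $U^*=(\phi_0,-\phi_1)$. Our space-time domains are contractible, so maps lift to the universal cover. In the proofs we may therefore take $N$ to be the sphere or the hyperbolic space $\mathbb H^n$.

\subsection{Our approach to the control problem}

Write $x=(x_1,y)$ with $y\in\R^{d-1}$, and introduce the null coordinates
\[
\alpha=\frac{t-x_1}{2}-3,\qquad \beta=\frac{t+x_1}{2}.
\]
Equation (\ref{E:wm}) becomes
\begin{equation}\label{E:null}
D_\alpha\p_\beta\phi=\sum_i D_{y_i}\p_{y_i}\phi .
\end{equation}
In a thin layer $0\le\alpha\le\delta$ the right side is negligible. Each curve $\beta\mapsto\phi$ then evolves separately, and keeps its speed. On the side $\beta=0$ of the layer, which lies outside the domain, we are free to prescribe the map. We choose it so that all the curves are straightened onto one geodesic $\gamma$.

If $\gamma$ has unit speed, $\gamma(\theta)$ is a wave map exactly when the real function $\theta$ solves the linear wave equation. Behind the layer the problem is therefore almost linear.

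\subsection{Properties of the Cauchy problem}

We use the following standard facts; see \cite{SS}. Smooth solutions are unique and propagate at speed one. If $\phi$ is a smooth wave map on $[0,T]\times\R^d$, compactly supported perturbations of $\phi[0]$ that tend to zero in $C^\infty$, with supports in a fixed set, eventually give solutions on $[0,T]$. These solutions tend to $\phi$ in $C^\infty$.

Let $X^m=H^m\times H^{m-1}$, with $m>d/2+1$. In normal coordinates at a point of $N$, the flow over a fixed time is a $C^1$ map near the origin of $X^m(\R^d)$. Its derivative at the origin is the free wave group $S(t)$.

We also need the large-data regularity theorem, in the form proved by Sterbenz and Tataru. For hyperbolic targets it is also due to Tao \cite{Tao} and to Krieger and Schlag \cite{KS}.

\begin{prop}[\cite{ST}]\label{P:ST}
Let $d=2$, and let the target be a compact manifold that admits no non-constant harmonic map of finite energy from $\R^2$. Then smooth data that are constant outside a compact set generate a global smooth wave map.
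\end{prop}

\section{Well-posedness of a characteristic boundary problem}

In this section we consider (\ref{E:null}) in a wedge $W=[0,a]\times[0,b]\times\R^{d-1}$, with the conditions
\begin{equation}\label{E:goursat}
\phi(0,\beta,y)=c(\beta,y),\qquad \phi(\alpha,0,y)=G(\alpha,y),\qquad c(0,y)=G(0,y).
\end{equation}
The causal past in $W$ of a point $(\alpha,\beta,y)$ lies in $|y'-y|\le2\sqrt{\alpha\beta}$.

Differentiate (\ref{E:null}) $j$ times in $\alpha$ and restrict to $\alpha=0$. The result is a transport equation for $V_j=D_\alpha^j\p_\alpha\phi$:
\begin{equation}\label{E:transport}
D_\beta V_j=\text{an expression in $c,V_0,\dots,V_{j-1}$ and their $(\beta,y)$-derivatives}.
\end{equation}
These equations can be solved successively, in both directions, along the whole $\beta$-interval. The Taylor series of $\phi$ along $\alpha=0$ is thus determined by $c$ and by its value at one $\beta$. In particular, two solutions on opposite sides of this plane join smoothly if they have the same trace and the same Taylor series at one $\beta$.

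\begin{prop}\label{P:goursat}
Let $\phi_\lambda$ be a wave map on $W$ that is smooth jointly in the variables and in a parameter $\lambda$ from a closed ball $\Lambda$. Suppose that a sequence of data (\ref{E:goursat}) converges to the data of $\phi_\lambda$ in $C^\infty_{\rm loc}$, jointly with $\lambda$. Let $K\subset W$ be compact. Then, eventually, the problem has a unique smooth solution in the causal past of $K$, and these solutions converge to $\phi_\lambda$ in $C^\infty(K\times\Lambda)$. The data are needed only near the causal past of $K$.
\end{prop}

\begin{proof}
We use Rendall's reduction to the Cauchy problem \cite{Rendall}. Write the unknown as $\exp_{\phi_\lambda}w$, and express $w$ in a frame along $\phi_\lambda$. This gives a semilinear wave system, solved by $w=0$, with characteristic data tending to zero.

By (\ref{E:transport}) and its analogue on $\beta=0$, the Taylor series of $w$ along both faces are determined and tend to zero. Borel's construction, with one choice of cutoffs for the whole sequence, gives smooth functions $w^0\to0$ with these Taylor series. Their residuals tend to zero and vanish to infinite order on both faces. Hence the residuals remain smooth when extended by zero to $\{\alpha<0\}\cup\{\beta<0\}$.

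Now solve the Cauchy problem for $w-w^0$ with zero data in the past, after cutting off away from the causal past of $K$. The source tends to zero in $C^\infty$. The energy estimates for the system and its $\lambda$-derivatives show that the solution eventually exists and tends to zero in $C^\infty$. By finite speed of propagation it vanishes on both faces. Uniqueness follows from the energy estimate.
\end{proof}

\section{Solution of the control problem}

\subsection{Decay in a dissipative layer}

Let $\Y=\{y:|y|\le13\}$, and let $\gamma$ be a unit-speed geodesic. Let $c(s;y)$, $(s,y)\in[0,L]\times\Y$, be a smooth family of unit-speed curves with $c(s;y)=\gamma(s)$ for $s$ near $0$. For each $y$, consider the one-dimensional problem
\begin{equation}\label{E:layer}
D_\tau\p_s\psi=0,\qquad \psi(0,s)=c(s;y),\qquad \psi(\tau,0)=\gamma(\kappa\tau),
\end{equation}
for $\tau\ge0$ and $0\le s\le L$. The length $|\psi_s|$ does not depend on $\tau$, and $|\psi_\tau|$ does not depend on $s$, so both equal $1$. This a priori bound gives a global solution, smooth in $(\tau,s,y)$.

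The last condition in (\ref{E:layer}) amounts to $\psi_\tau=\kappa\psi_s$ on $s=0$. It is satisfied by the geodesic solution $\gamma(\kappa\tau+s)$, and it is our counterpart of the boundary condition of \cite{NK}.

Let $\mathcal T_\tau$ be the isometry of $N$ that takes $\gamma(\kappa\tau)$ to $\gamma(0)$, with differential equal to parallel transport along $\gamma$.

\begin{lemma}\label{L:decay}
As $\tau\to\infty$, $\mathcal T_\tau\psi(\tau,s;y)\to\gamma(s)$ in $C^\infty([0,L]\times\Y)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the equations for the error.}
On $\tau=0$, choose an orthonormal frame $\nu_1,\dots,\nu_{n-1}$ of $\psi_s^\perp$ such that $D_s\nu_i$ is parallel to $\psi_s$ and the frame at $s=0$ does not depend on $y$. Extend it by $D_\tau\nu_i=0$. It remains orthogonal to $\psi_s$. Put
\[
k_i=\langle D_s\psi_s,\nu_i\rangle,\qquad p_i=-\kappa\langle\psi_\tau,\nu_i\rangle,\qquad q=\kappa\langle\psi_\tau,\psi_s\rangle .
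\]
Since the curvature is constant,
\[
D_\tau D_s\nu_i=-\kappa\langle\psi_\tau,\nu_i\rangle\psi_s,\qquad
D_\tau D_s\psi_s=\kappa\big(\psi_\tau-\langle\psi_\tau,\psi_s\rangle\psi_s\big).
\]
The first identity shows that $D_s\nu_i=-k_i\psi_s$ for all $\tau$. The second, together with $D_s\psi_\tau=0$, gives
\begin{equation}\label{E:MB}
k_\tau=-p,\qquad p_s=qk,\qquad q_s=-k\cdot p,\qquad (p,q)|_{s=0}=(0,1),
\end{equation}
with $|p|^2+q^2=1$. By uniqueness, $\psi=\gamma(\kappa\tau+s)$ near $s=0$, so $k$, $p$ and $1-q$ vanish there. All bounds below are uniform in $y\in\Y$.

\emph{Step 2: dissipation.}
System (\ref{E:MB}) implies the two balance laws
\[
\p_\tau\frac{|k|^2}{2}=q_s,\qquad
\p_\tau\Big(\frac{|k_s|^2}{2}-\frac{|k|^4}{8}\Big)=-\p_s\frac{q|k|^2}{2}.
\]
Fix $s\le L$. Integrating the first law gives
\begin{equation}\label{E:diss}
\frac{d}{d\tau}\,\frac12\|k\|^2_{L^2(0,s)}=-\big(1-q(\tau,s)\big)\le0 .
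\end{equation}
Thus $\|k\|_{L^2(0,s)}$ is non-increasing, and $\int_0^\infty(1-q(\tau,s))\,d\tau\le C$.

Let $A=\|k_s\|^2_{L^2(0,s)}$. Then $\sup_{[0,s]}|k|^2\le2\|k\|_{L^2(0,s)}A^{1/2}\le CA^{1/2}$. For a suitable constant $C_0$ it follows that
\[
H=C_0+\int_0^s\Big(\frac{|k_s|^2}{2}-\frac{|k|^4}{8}\Big)\ \ge\ 1+\frac A4 .
\]
The second law gives
\[
H_\tau+\tfrac12|k(\tau,s)|^2=\tfrac12\big(1-q(\tau,s)\big)|k(\tau,s)|^2\le C\big(1-q(\tau,s)\big)H .
\]
By Gronwall's inequality, $H$ is bounded and $\int_0^\infty|k(\tau,s)|^2d\tau\le C$, uniformly in $s$. Write $|\cdot|_m$ for the norm of $H^m(0,L)$. We have shown that
\begin{equation}\label{E:base}
|k|_1\in L^\infty_\tau,\qquad |k|_0\in L^2_\tau .
\end{equation}
As $|k|_0$ is non-increasing, we also get $|k|_0^2\le C/\tau$.

\emph{Step 3: derivatives in $s$.}
Let $J$ denote integration from $0$ to $s$. By (\ref{E:MB}),
\begin{equation}\label{E:k}
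k_\tau+Jk=J\big((1-q)k\big).
\end{equation}
Suppose that $u_\tau+Ju=f$, with $u$ and $f$ vanishing near $s=0$. Apply $\p_s^m$, $m\ge1$, multiply by $\p_s^mu$, and integrate over $(0,s)$:
\[
\frac12\frac{d}{d\tau}\|\p_s^mu\|^2_{L^2(0,s)}+\frac12|\p_s^{m-1}u(\tau,s)|^2=\int_0^s\p_s^mu\cdot\p_s^mf .
\]
With the Poincar\'e inequality this yields, for every $\tau_1$,
\begin{equation}\label{E:lin}
\sup_{\tau\le\tau_1}|u|_m+\Big(\int_0^{\tau_1}|u|_{m-1}^2\,d\tau\Big)^{1/2}\le C_m\Big(|u(0)|_m+\int_0^{\tau_1}|f|_m\,d\tau\Big).
\end{equation}

Assume that $|k|_m\in L^\infty_\tau$ and $|k|_{m-1}\in L^2_\tau$ for some $m\ge1$. The differential equations in $s$ from (\ref{E:MB}) give
\[
|p|_m\le C|k|_{m-1},\qquad |1-q|_m\le C|k|_{m-1}|p|_m\le C|k|_{m-1}^2 .
\]
Hence the right side of (\ref{E:k}) has $H^{m+1}$ norm at most $C|k|_{m-1}^2|k|_m$, which is in $L^1_\tau$. Estimate (\ref{E:lin}) now gives the assumption with $m+1$ in place of $m$. Starting from (\ref{E:base}), we obtain the case $\mu=0$ of the following claim: for all $m$,
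\begin{equation}\label{E:claim}
|\p_y^\mu k|_m,\ |\p_y^\mu p|_m\in L^2_\tau\cap L^\infty_\tau,\qquad |\p_y^\mu(1-q)|_m\in L^1_\tau\cap L^\infty_\tau .
\end{equation}

\emph{Step 4: derivatives in $y$.}
Let $|\mu|\ge1$, and assume (\ref{E:claim}) for all lower orders. The functions $(u,P,Q)=\p_y^\mu(k,p,q)$ satisfy
\[
P_s=qu+Qk+\ell_1,\qquad Q_s=-u\cdot p-k\cdot P+\ell_2,\qquad (P,Q)|_{s=0}=0 .
\]
Each term of $\ell_1$ is a product of lower-order derivatives of $1-q$ and $k$. Each term of $\ell_2$ is a product of lower-order derivatives of $k$ and $p$. Therefore $\ell=|\ell_1|_m+|\ell_2|_m$ lies in $L^1_\tau\cap L^\infty_\tau$ for every $m\ge1$.

Solving this linear system in $s$, and then using its second equation once more, we get
\begin{equation}\label{E:PQ}
|P|_m\le C(|u|_m+\ell),\qquad |Q|_m\le C(|k|_m+|p|_m)|u|_m+C\ell .
\end{equation}
Differentiating (\ref{E:k}) gives $u_\tau+Ju=f$ with $f=J((1-q)u-Qk-\ell_1)$. Thus
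\[
|f|_m\le C\big(|1-q|_m+|k|_m^2+|k|_m|p|_m\big)|u|_m+C\ell .
\]
The coefficient of $|u|_m$ is integrable in $\tau$. By (\ref{E:lin}) and Gronwall's inequality, $|u|_m\in L^\infty_\tau$ and $|u|_{m-1}\in L^2_\tau$, for every $m$. Together with (\ref{E:PQ}) this proves (\ref{E:claim}).

\emph{Step 5: conclusion.}
All $(s,y)$-derivatives of $k$ are bounded uniformly in $\tau$, and $k\to0$ in $L^2$. By interpolation, $k\to0$ in $C^\infty([0,L]\times\Y)$. The curve $\mathcal T_\tau\psi(\tau,\cdot\,;y)$ solves the frame equations of Step 1 with curvature $k$. Its initial point and frame depend on neither $\tau$ nor $y$. It therefore converges to the solution with $k=0$, which is $\gamma$.
\end{proof}

\subsection{Reduction to a geodesic}

Lemma \ref{L:decay} applies to curves with non-vanishing velocity. We first arrange this by adding a rapidly rotating wave, which enters from outside the ball.

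\begin{lemma}\label{L:immersed}
Let $U$ satisfy Condition \ref{A:reg}. There are a smooth wave map $\phi^1$ on $[0,10]\times\R^d$, with $\phi^1[0]=U$ on $B_1$, and a smooth map $c:[0,6]\times\Y\to N$ such that:
\begin{itemize}
\item[(a)] $c=\phi^1|_{\alpha=0}$ for $\beta\ge1$;
\item[(b)] $\p_\beta c$ vanishes nowhere;
\item[(c)] for $\beta$ near $0$, $c$ is independent of $y$ and runs along a geodesic.
\end{itemize}
\end{lemma}

\begin{proof}
We use single-phase geometric optics, as in \cite{JR}. Choose an orthonormal frame $e_1,\dots,e_n$ along $\phi^\circ$ with $D_\alpha e_i=0$, and write $\phi=\exp_{\phi^\circ}(\sum w^ie_i)$. With $\Box=\p_\alpha\p_\beta-\Delta_y$, equation (\ref{E:null}) takes the form
\begin{equation}\label{E:w}
\Box w=M(t,x,w,w_\alpha)\,w_\beta+E(t,x,w,w_\alpha,\nabla_yw).
\end{equation}
Here $M$ and $E$ are smooth for small $w$. We have $E(t,x,0,0,0)=0$ because $\phi^\circ$ is a solution, and $M(t,x,0,0)=0$ because $D_\alpha e_i=0$.

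Take $\zeta(\beta,y)\in C_c^\infty(\{\beta>1/2\})$ equal to $1$ on $[3/4,6]\times\Y$. Let $a>0$ be a constant, to be fixed below. We look for an approximate solution $w^\varepsilon=\sum_{j=1}^m\varepsilon^jW_j(t,x,\beta/\varepsilon)$, with $m>d/2+1$ and profiles $2\pi$-periodic in the last variable $\vartheta$. Split each $W_j$ into its mean $\overline W_j$ and its oscillating part $\widetilde W_j$. Put
\[
\widetilde W_1=a\,\zeta(\beta,y)\,(\cos\vartheta,\sin\vartheta,0,\dots,0).
\]
Then the equation at order $\varepsilon^0$, which is $\p_\alpha\p_\vartheta W_1=0$, holds. At order $\varepsilon^j$, $1\le j<m$, the equation reads
\[
\p_\alpha\p_\vartheta W_{j+1}+\Box W_j=R_j(W_1,\dots,W_j).
\]
The mean $\overline W_j$ enters $R_j$ only through the linearization of $E$ and through the term $M'(\overline W_j,\p_\alpha\overline W_j)\p_\vartheta W_1$, where $M'$ is the linearization of $M$. The latter term has mean zero.

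The mean of the equation is therefore a linear wave system for $\overline W_j$ with a known source. We solve it with zero Cauchy data. The oscillating part then gives $\widetilde W_{j+1}$ by integration in $\alpha$ from $t=0$. We set $\overline W_m=0$. All the profiles are compactly supported in $x$, and every $\widetilde W_j$ vanishes off the support of $\zeta$. Since $\beta\le1/2$ on $\{0\}\times B_1$, the Cauchy data of $w^\varepsilon$ vanish there.

The residual of $w^\varepsilon$ is $O(\varepsilon^m)$, and so are its derivatives $(\varepsilon\p_x)^\mu$. The same derivatives of $(w^\varepsilon,\p w^\varepsilon)$ are bounded. Seek an exact solution $w^\varepsilon+z$, where $z$ has zero Cauchy data, and put
\[
Z(t)=\sum_{|\mu|\le m}\|(\varepsilon\p_x)^\mu(z,\p z)(t)\|_{L^2}.
\]
As long as $(z,\p z)$ is small in $L^\infty$, the energy and Moser inequalities give $Z(t)\le C\int_0^t(Z+\varepsilon^m)$. Also $\|(z,\p z)\|_{L^\infty}\le C\varepsilon^{-d/2}Z$. By continuity, for small $\varepsilon$ the solution exists on $[0,10]$ and $\|z\|_{C^1}=O(\varepsilon)$. This defines $\phi^1$, with
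\[
w=\varepsilon\widetilde W_1(\beta,y,\beta/\varepsilon)+\rho^\varepsilon,\qquad \|\rho^\varepsilon\|_{C^1}=O(\varepsilon).
\]

It remains to define $c$. Let $c^\circ$ be the restriction of $\phi^\circ$ to $\alpha=0$, $(\beta,y)\in[3/4,6]\times\Y$. Since $\Y$ is contractible, we can extend $c^\circ$ and the orthonormal frame to $[0,6]\times\Y$ so that they are constant for $\beta\le1/2$. This extension does not involve $a$, and we now fix $a>\sup|\p_\beta c^\circ|$. Let $\chi(\beta)$ be a cutoff equal to $0$ for $\beta\le3/4$ and to $1$ for $\beta\ge1$. Put
\[
c=\exp_{c^\circ}\Big(\varepsilon a\big(\cos(\beta/\varepsilon)\,e_1+\sin(\beta/\varepsilon)\,e_2\big)+\chi\rho^\varepsilon\Big).
\]
Then (a) holds. Moreover $|\p_\beta c|\ge a-|\p_\beta c^\circ|-O(\varepsilon)$, which gives (b) for small $\varepsilon$. For $\beta\le1/2$ the map $c$ is a single immersed curve, independent of $y$. Cutting off its curvature near $\beta=0$, and integrating the frame equations backward from $\beta=1/2$, gives (c) as well.
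\end{proof}

\begin{prop}\label{P:sweep}
Let $U$ satisfy Condition \ref{A:reg}. There are a unit-speed geodesic $\gamma$, smooth real functions $\theta_0,\theta_1$ on $B_2$, isometries $\mathcal I_j$ of $N$, and smooth wave maps $\phi_j$ defined on $[0,9]\times B_1$ and near $\{9\}\times B_2$, such that $\phi_j[0]=U$ and
\[
\mathcal I_j\phi_j[9]\longrightarrow\big(\gamma(\theta_0),\theta_1\gamma'(\theta_0)\big)\quad\text{in }C^\infty(B_2).
\]
\end{prop}

\begin{proof}
Take $\phi^1$ and $c$ from Lemma \ref{L:immersed}. Let $\gamma$ be the geodesic in (c), with $\gamma(0)=c(0,y)$. Put $s(\beta,y)=\int_0^\beta|\p_\beta c|$. Parametrize the curves $c(\cdot,y)$ by arclength, prolong them smoothly to a common interval $[0,L]$, and let $\psi$ solve (\ref{E:layer}).

Fix $\Phi>0$. Let $h:[0,1]\to[0,\Phi]$ be smooth, equal to $0$ on $[0,1/3]$ and to $\Phi$ on $[2/3,1]$. The equation in (\ref{E:layer}) is preserved by separate reparametrizations of its two variables. Hence
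\[
\Psi(\sigma,\beta;y)=\psi\big(h(\sigma),s(\beta,y);y\big)
\]
solves $D_\sigma\p_\beta\Psi=0$, with data $c(\beta,y)$ on $\sigma=0$ and $\gamma(\kappa h(\sigma))$ on $\beta=0$.

\emph{The layer.}
For $\beta\ge1$, the Taylor series of $\phi^1$ along $\alpha=0$ solves (\ref{E:transport}). Continue it to $\beta=0$ by the same equations. By Borel's lemma, its value at $\beta=0$ is the Taylor series of some smooth map $\exp_{\gamma(0)}\xi(\alpha,y)$, with $\xi(0,y)=0$. Let $\chi(\sigma)$ equal $1$ near $0$ and vanish for $\sigma\ge1/3$. In the layer $0\le\alpha\le\delta$, $0\le\beta\le6$, we solve (\ref{E:null}), (\ref{E:goursat}) with the data $c$ and
\[
G(\delta\sigma,y)=\exp_{\gamma(0)}\big(\chi(\sigma)\,\xi(\delta\sigma,y)+\kappa h(\sigma)\gamma'(0)\big).
\]

To do so, fix $|\lambda|\le12$ and substitute $\alpha=\delta\sigma$, $y=\lambda+\sqrt\delta\,\eta$. Equation (\ref{E:null}) keeps its form in the variables $(\sigma,\beta,\eta)$. As $\delta\to0$, the data converge in $C^\infty_{\rm loc}$, jointly with $\lambda$, to those of $\Psi(\sigma,\beta;\lambda)$. This map is an exact solution, independent of $\eta$.

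Proposition \ref{P:goursat} gives a solution near $\eta=0$ for all small $\delta$. By uniqueness, the solutions for different $\lambda$ are restrictions of one wave map $\phi$, defined in the layer for $|y|\le12$. Evaluating at $\eta=0$ gives
\[
\phi(\delta,\beta,y)\longrightarrow\psi\big(\Phi,s(\beta,y);y\big)\quad\text{in }C^\infty\text{ as }\delta\to0 .
\]
By the choice of $\xi$, the map $\phi$ joins $\phi^1$ smoothly across $\alpha=0$ wherever $\beta\ge1$.

\emph{Behind the layer.}
Take $\Phi_j\to\infty$ and $\mathcal I_j=\mathcal T_{\Phi_j}$. By Lemma \ref{L:decay}, if $\delta_j\to0$ fast enough, the corresponding solutions satisfy
\[
\mathcal I_j\phi_j(\delta_j,\beta,y)\longrightarrow\gamma\big(s(\beta,y)\big)\quad\text{in }C^\infty .
\]
Continue $\phi_j$ to $\alpha\ge\delta_j$ with the constant value $\gamma(\kappa\Phi_j)$ on $\beta=0$. After applying $\mathcal I_j$ and shifting $\alpha$ by $\delta_j$, the characteristic data converge to those of $\gamma(\theta)$. Here $\theta$ is the smooth solution of the linear problem
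\[
\Box\theta=0,\qquad \theta(0,\beta,y)=s(\beta,y),\qquad \theta(\alpha,0,y)=0 .
\]
Apply Proposition \ref{P:goursat} with $K=[0,3]\times[0,6]\times\{|y|\le2\}$, whose past lies in $|y|<11$. For large $j$ the continuation exists, and $\mathcal I_j\phi_j$ converges to $\gamma(\theta)$ on $K$. The junction at $\alpha=\delta_j$ is smooth, because the data on $\beta=0$ are constant near it.

On the part of $[0,9]\times B_1$ where $\alpha\ge0$, we have $\alpha\le2$ and $2\le\beta\le5$. Setting $\phi_j=\phi^1$ for $\alpha\le0$ thus gives a smooth wave map on this cylinder. On $\{9\}\times B_2$ we have $1/2\le\alpha\le5/2$ and $7/2\le\beta\le11/2$. The claim follows with $(\theta_0,\theta_1)=\theta[9]$.
\end{proof}

\subsection{Time reversal and exact control}

The remaining error is removed by a linear contraction argument.

\begin{lemma}\label{L:linear}
There are a time $T_*=T_*(d)$ and a linear operator $\mathcal L$ with the following properties. For each integer $m\ge1$, it maps $X^m(B_2)\times X^m(B_2)$ boundedly to compactly supported data in $X^m(\R^d)$. The free wave $v$ with initial state $\mathcal L(V_0,V_1)$ satisfies $v[0]=V_0$ and $v[T_*]=V_1$ on $B_2$.
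\end{lemma}

\begin{proof}
Let $\mathcal R$ be restriction to $B_2$. Let $\mathcal E$ extend data from $B_2$ to data supported in $B_3$, boundedly in every $X^m$. Put $K_\pm=\mathcal RS(\pm T)\mathcal E$, with $T\ge6$.

Strictly inside the light cone, the fundamental solution is zero for odd $d$, and is a multiple of $(t^2-|x|^2)^{(1-d)/2}$ for even $d$. Hence $K_\pm$ maps $X^1(B_2)$ to every $X^m(B_2)$, with norm at most $C_mT^{1-d}$. Fix $T=T_*$ so that both norms on $X^1(B_2)$ are at most $1/2$.

The wave $v[t]=S(t)\mathcal EF_0+S(t-T_*)\mathcal EF_1$ has the required states if
\[
F_0+K_-F_1=V_0,\qquad K_+F_0+F_1=V_1 .
\]
This system is solved in $X^1(B_2)$ by a Neumann series. Since $K_\pm$ are smoothing, the solution is bounded in each $X^m(B_2)$ by the data.
\end{proof}

\begin{theorem}\label{T:main}
Let $d\ge2$, and let $N$ be complete and connected, of dimension $n\ge2$ and constant curvature $\pm1$. Put $T_0=18+5T_*(d)$. Suppose that $U_0$ and $U_1^*$ satisfy Condition \ref{A:reg}. Then, for every $T\ge T_0$ and every integer $r\ge2$, there is a wave map $\phi\in C^r([0,T]\times B_1;N)$ with
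\[
\phi[0]=U_0,\qquad \phi[T]=U_1 .
\]
\end{theorem}

\begin{proof}
Two $C^r$ wave maps on consecutive time intervals join to a $C^r$ wave map if their states agree at the common time, because (\ref{E:wm}) determines the higher time derivatives. We may therefore work in stages. Fix an integer $m>d/2+r$.

\emph{Step 1: states near a constant.}
Use normal coordinates at a point $o\in N$. For small $V_0,V_1\in X^m(B_2)$, solve (\ref{E:wm}) with initial state $\mathcal L(V_0,V_1)$. Let $\mathcal F(V_0,V_1)$ be the state of the solution on $B_2$ at time $T_*$. The map $\mathcal F$ is $C^1$, $\mathcal F(0,0)=0$, and its derivative in $V_1$ at the origin is the identity. By the implicit function theorem, for every small $V_0$ there is a $V_1$ with $\mathcal F(V_0,V_1)=0$. So every state close to $(o,0)$ in $X^m(B_2)$ is steered to $(o,0)$ in time $T_*$. The solution is of class $C^r$ by Sobolev embedding.

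\emph{Step 2: from $U_0$ to a constant.}
Apply Proposition \ref{P:sweep} to $U_0$. By Lemma \ref{L:linear}, there is a smooth real free wave $v$ with $v[0]=(\theta_0,\theta_1)$ and $v[T_*]=0$ on $B_2$. Then $\gamma(v)$ is a smooth wave map, whose state on $B_2$ at time $T_*$ is $(\gamma(0),0)$.

Use a cutoff in $B_2$ to form states that equal $\mathcal I_j\phi_j[9]$ on $B_1$, equal $\gamma(v)[0]$ outside $B_2$, and converge to $\gamma(v)[0]$ in $C^\infty$. For large $j$, the solutions with these initial states exist up to time $T_*$. Their final states converge to $(\gamma(0),0)$ in $C^\infty(B_2)$. Fix $j$ so large that Step 1 applies, and undo the isometry $\mathcal I_j$. We have steered $U_0$, on $B_1$, to a constant state $(o_0,0)$ in time $9+2T_*$.

\emph{Step 3: time reversal.}
In the same way $U_1^*$ is steered to a constant state $(o_1,0)$. The time reversal of that solution leads from $(o_1,0)$ to $U_1$, in time $9+2T_*$.

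Let $\gamma_1$ be a unit-speed geodesic with $\gamma_1(0)=o_0$ and $\gamma_1(l)=o_1$. Lemma \ref{L:linear} gives a smooth free wave $v_1$ with states $(0,0)$ and $(l,0)$ on $B_2$ at times $0$ and $T_*$. The wave map $\gamma_1(v_1)$ joins the two constants. The total time is $T_0$. If $T>T_0$, we wait at $o_0$.
\end{proof}

\subsection{The energy-critical case}

In two dimensions, with a hyperbolic target, no assumption on the states is needed.

\begin{corollary}\label{C:2d}
Let $d=2$ and $\kappa=-1$. Let $\Omega$ be a smooth domain contained in a disc of radius $R$, and let $T\ge RT_0$. Any two smooth states on the closed disc are joined in time $T$ by a wave map of class $C^r$, for any prescribed $r\geq 2$. In particular, their restrictions to $\Omega$ are joined by Dirichlet boundary control.
\end{corollary}

\begin{proof}
By scaling, take $R=1$. Lift a given state to $\mathbb H^n$, and extend it smoothly to $\R^2$ so that it is constant outside a compact set. Project it to a compact hyperbolic $n$-manifold; such manifolds exist for every $n$ \cite{Borel}. A negatively curved compact manifold admits no non-constant harmonic map of finite energy from $\R^2$. Proposition \ref{P:ST} gives a global smooth solution, which lifts back to $\mathbb H^n$. Thus every smooth state satisfies Condition \ref{A:reg}, and Theorem \ref{T:main} applies.
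\end{proof}

We finish with interior control on $\mathbb T^2=\R^2/\mathbb Z^2$. The control $f$ is a vector field along the map:
\begin{equation}\label{E:forced}
D_t\p_t\phi-D_{x_1}\p_{x_1}\phi-D_{x_2}\p_{x_2}\phi=f .
\end{equation}

\begin{theorem}\label{T:torus}
Let $\kappa=-1$, $T\ge T_0$ and $r\ge2$. Let $\omega\subset\mathbb T^2$ be an open neighborhood of the edges of the fundamental square. Two smooth states on $\mathbb T^2$ are joined in time $T$ by a $C^r$ solution of (\ref{E:forced}), with $f$ supported in $[0,T]\times\omega$, if and only if their underlying maps are homotopic.
\end{theorem}

\begin{proof}
A controlled solution is a homotopy, so the condition is necessary. Conversely, choose a smooth homotopy on $[0,T]\times\mathbb T^2$ that has the prescribed states at both ends. Lift it to a map $H:[0,T]\times\R^2\to\mathbb H^n$. Corollary \ref{C:2d} gives a $C^r$ wave map $\psi$ on $[0,T]\times B_1$ with the same end states as $H$.

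Let $Q=[-1/2,1/2]^2\subset B_1$. Let $\chi$ be a cutoff supported in the interior of $Q$ and equal to $1$ near $Q\setminus\omega$. The map
\[
\exp_H\big(\chi\exp_H^{-1}\psi\big)
\]
has the same end states as $H$. It equals $H$ near $\p Q$, so it descends to a map from $[0,T]\times\mathbb T^2$ to $N$. It equals $\psi$ near $Q\setminus\omega$, so the left side of (\ref{E:forced}) is supported in $[0,T]\times\omega$.
\end{proof}

\section{Conclusions}

We have shown that smooth wave maps from a disc into a hyperbolic manifold are globally exactly controllable, in a time proportional to the radius and independent of the data. The same holds in higher dimensions and for spheres under Condition \ref{A:reg}. As in \cite{NK}, the argument rests on a boundary condition that the reference solution satisfies and that dissipates the error; here the dissipation is expressed by (\ref{E:diss}).

Compared to \cite{KX,CKX1,CKX2}, the domain has higher dimension and the time is uniform for all admissible states. Our other hypotheses are more restrictive. The states are smooth rather than of finite energy, the control surrounds the uncontrolled region, and constant curvature is used to derive (\ref{E:MB}). We do not claim that $T_0$ is optimal, and we give no bound on the size of the control. Condition \ref{A:reg} is also stronger than the evident necessary condition, which concerns only the domain of dependence of the ball.

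\end{document}
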